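\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\PG}{PG}

\title[Well-quasi-ordering group-labeled graphs]{Well-quasi-ordering group-labeled graphs and their matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Robertson and Seymour proved that graphs are well-quasi-ordered by minors. We prove the same for graphs whose edges are labeled by any fixed finite group, abelian or not.

We then apply this result to biased graphs and matroids. Every minor-closed class of biased graphs labelable by a fixed finite group has finitely many excluded minors, as conjectured by Brettell, Campbell, Funk, and Mayhew. The lift matroids and the frame matroids over a finite group are well-quasi-ordered, and so are Walsh's higher-rank lifts.
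\end{abstract}

\maketitle

\section{Introduction}

When the edges of a graph are labeled by a group $\Gamma$, the cycles whose labels multiply to the identity form a linear class. These \emph{balanced} cycles define a biased graph, and with it Zaslavsky's lift and frame matroids \cite{Z}. Walsh \cite{Walsh} obtained lifts of higher rank from labelings by $\bZ_p^j$, and Bernstein and Walsh \cite{BW} determined which finite groups admit such lifts. Much of the interest in these constructions comes from their role in the structure theory of matroid minors \cite{GGW06}. This paper asks whether group-labeled graphs behave as well under minors as graphs do.

A quasi-order is a \emph{well-quasi-order} if every infinite sequence $x_1,x_2,\dots$ has $x_i\le x_j$ for some $i<j$. For unlabeled graphs there is the following theorem \cite{RS20}.

\begin{theorem}[Robertson, Seymour '04]\label{gmt}
Finite graphs are well-quasi-ordered by minors.
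\end{theorem}

A \emph{minor} of a $\Gamma$-labeled graph is obtained by deleting edges and vertices, switching at vertices, and contracting non-loop edges labeled by the identity. Only such edges may be contracted, so the labeled versions of Theorem \ref{gmt} do not apply. Our main result extends the theorem to this setting.

\begin{theorem}\label{main}
For each finite group $\Gamma$, the $\Gamma$-labeled graphs are well-quasi-ordered by minors.
\end{theorem}

The statement fails for every infinite group \cite{DFP}. The case $\Gamma=\bZ_2$ shows that graphs are well-quasi-ordered by odd minors. The abelian case was announced in the course of the matroid minors project of Geelen, Gerards, and Whittle; see \cite{GGW06} for the project and \cite{GG} for a first step. We know of no published proof for any nontrivial group, and of no announcement for non-abelian groups. Huynh's recent work on the related disjoint paths problem \cite{Huynh} also concerns abelian groups.

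Our first application proves a conjecture of Brettell, Campbell, Funk, and Mayhew \cite[Conjecture 1.3]{BCFM}. The excluded minors here are taken among all biased graphs.

\begin{theorem}\label{biased}
For each finite group $\Gamma$, every minor-closed class of $\Gamma$-labelable biased graphs has finitely many excluded minors.
\end{theorem}

The second application concerns matroids. Given a projection $K$ of $\PG(j-1,p)$, the construction of \cite{Walsh} assigns to each $\bZ_p^j$-labeled graph $G$ a lift of $M(G)$, which we call its \emph{$K$-lift}. The rank of a set $X$ in this lift is $r_{M(G)}(X)$ plus the rank in $K$ of the nonzero values of the cycles in $X$.

\begin{theorem}\label{matroids}
For each finite group $\Gamma$, the lift matroids and the frame matroids of $\Gamma$-labeled graphs are well-quasi-ordered by minors. For each projection $K$ of $\PG(j-1,p)$, so are the $K$-lifts.
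\end{theorem}

We do not use Theorem \ref{gmt}, but we follow the plan of its proof \cite{RS17,RS20}: reduce to a single tangle, draw that tangle in a surface, and argue by induction on the surface and on the labels that it carries. We quote the structure theorem and a routing theorem of Robertson and Seymour, a packing theorem of Pap, and two facts about branch-width.

The main new difficulty is that a path routed through the surface has an unknown value. Its homotopy class determines this value only modulo a normal subgroup. We correct the error by sending the path through discs in which the value can be adjusted. In a non-abelian group it is not clear that such discs exist, and Lemma \ref{groups} provides them.

Sections 3 and 4 develop the surface theory, and Section 5 gives the reduction to tangles. Sections 6 and 7 carry out the two inductions, and Section 8 contains the applications.

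\section{Preliminaries}

Graphs are finite and may have loops and parallel edges. Fix a finite group $\Gamma$. In a \emph{$\Gamma$-labeled graph}, the two directions of each edge have mutually inverse labels in $\Gamma$. The \emph{value} of a walk is the product of its labels. \emph{Switching} at $v$ by $g$ multiplies the labels leaving $v$ by $g$ on the left, and those entering $v$ by $g^{-1}$ on the right. In a connected graph, the values of the closed walks at a vertex form the \emph{holonomy} group, which is well-defined up to conjugacy.

The induction needs two decorations. Fix a quasi-order $\Omega$ on which $\Gamma$ acts by order-preserving maps. From now on, a graph is $\Gamma$-labeled and has a list of \emph{roots}, with repetition allowed, and a finite set of \emph{marks}. Each mark sits at a vertex and has a label in $\Omega$, on which switching at that vertex acts.

We write $G\le G'$ if, after switching $G'$ at non-roots, there are disjoint identity-labeled trees $T_v\subseteq G'$, for $v\in V(G)$, so that
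\begin{itemize}
\item the edges $uv$ of $G$ map injectively to edges from $T_u$ to $T_v$ that have the same labels and lie in none of the trees,
\item the marks at $v$ map injectively to marks on $T_v$ whose labels are at least as large, and
\item the root lists have equal length, and if $v$ is the $j$th root of $G$, then $T_v$ contains the $j$th root of $G'$.
\end{itemize}
A set of graphs is \emph{tame} if $\le$ well-quasi-orders it. A sequence is \emph{bad} if no term is below a later one.

A \emph{$q$-piece} is a graph whose roots are $q$ left roots, $q$ right roots, and a list of \emph{apexes}. It has $q$ disjoint identity-labeled paths, its \emph{tracks}, which avoid the apexes and join corresponding left and right roots. A track may be a single vertex. A \emph{chain} is formed from a sequence of $q$-pieces by identifying corresponding apexes, and identifying the right roots of each piece with the left roots of the next.

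\begin{lemma}\label{glue}
\begin{enumerate}[(i)]
\item A set is tame if it is well-quasi-ordered when we also allow switching at the roots and reordering them.
\item Gluing boundedly many members of a tame set along roots, and keeping some of those roots, gives a tame set.
\item The chains formed from a tame set of $q$-pieces form a tame set.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take an infinite increasing subsequence in the weaker order. Each step acts on the $r$ roots by an element of the finite group $\Gamma\wr S_r$. Two of the partial products are equal, and the corresponding terms are related by $\le$. For (ii), there are finitely many gluing patterns, and models can be glued. For (iii), apply Higman's lemma and use the tracks of the skipped pieces.
\end{proof}

We often work with a sequence of objects and suppress its index. Fix a non-principal ultrafilter on the indices. A statement \emph{holds} if it holds for almost all indices. A quantity is \emph{bounded} if it is at most some constant for almost all indices, and is \emph{unbounded} otherwise. By diagonalization, a construction that is possible for each fixed value of a parameter is possible for some unbounded value. No tame set contains almost all terms of a bad sequence.

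Let $H\le\Gamma$ and $A\subseteq V(G)$. An \emph{$(A,H)$-path} is a path that joins two distinct vertices of $A$ and has value outside $H$. The next theorem follows from Pap's min-max theorem \cite{Pap}, applied to the action of $\Gamma$ on the cosets of $H$. For trivial $H$ it is due to Chudnovsky et al.\ \cite{CGG}.

\begin{theorem}\label{pap}
For each $k$, there are either $k$ disjoint $(A,H)$-paths or at most $2k$ vertices meeting every $(A,H)$-path.
\end{theorem}

The second part of the next lemma uses an argument from \cite{GGRSV}.

\begin{lemma}\label{paths}
\begin{enumerate}[(i)]
\item Suppose that $|A|\ge2$, that $A$ lies in one component, and that there is no $(A,H)$-path. Let $G_A$ be the union of the paths between vertices of $A$. After switching outside $A$, all labels of $G_A$ lie in $H$. Every path with both ends in $G_A$ lies in $G_A$.
\item Suppose that there are $k$ disjoint $(A,H)$-paths, and that $T_a\ni a$, for $a\in A$, are disjoint trees. Then there are $k$ disjoint $(A,H)$-paths that meet only the trees of their $2k$ ends.
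\end{enumerate}
\end{lemma}
\begin{proof}
For (i), add a vertex adjacent to all of $A$. It forms a block with $G_A$, which gives the last assertion. Build this block by ears, starting from the new vertex and a minimal tree containing $A$. The tree can be switched into $H$. Each ear extends, through edges already labeled in $H$, to a path between two vertices of $A$. So its value lies in $H$, and we can switch its labels into $H$ at its internal vertices.

For (ii), choose the paths with as few edges outside the trees as possible. Suppose that they meet $T_a$ and that $a$ is not an end. Follow $T_a$ from $a$ to the first path met. One of the two resulting parts of that path extends to an $(A,H)$-path ending at $a$. This saves an edge outside the trees, a contradiction.
\end{proof}

\section{Paintings}

In this section we define the graphs on surfaces to which the induction applies. The name comes from \cite{RS17}, although our definition differs. Surfaces are compact and connected and have nonempty boundary. A \emph{cuff} is a boundary component, and a \emph{collar} is an annular neighborhood of one cuff.

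A \emph{cell label} is a graph whose roots are the apexes and one, two, or three distinct \emph{nodes}. If it has at least two nodes, they must be the leaves of an identity-labeled tree that avoids the apexes. A \emph{side type} is a tame set of $q$-pieces, for a single $q$, each with two further distinct roots off its tracks. These two roots are also called nodes.

A \emph{scheme} consists of subgroups $N\trianglelefteq H\le\Gamma\times\{\pm1\}$ with $N\le\Gamma\times\{1\}$, a tame set $\cC$ of cell labels, a surface $\Sigma$, and a finite list of side types. All of its labels and pieces have the same number of apexes.

\begin{definition}
A \emph{painting} for this scheme is a loopless graph drawn in $\Sigma$, with the following data. We call this graph the \emph{skeleton}, its vertices \emph{nodes}, and its edges \emph{links}.
\begin{enumerate}[(a)]
\item For each side type there is a \emph{side}, which is a directed path in $\partial\Sigma$ with at least one link. The sides are disjoint, and other links meet $\partial\Sigma$ only in nodes. Each side link carries a piece of the given type.
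\item There is a set of \emph{cells}. Each is a small disc attached at one node, a link, or a triangular face with its links. Every link lies in exactly one cell. Each cell carries a label from $\cC$, unless it is \emph{virtual}. A virtual cell is a side link whose piece has a specified path between its nodes, avoiding the tracks and apexes.
\item Each node has a local orientation. Each non-virtual cell has an orientation, which for a triangle agrees with the order of the nodes of its label. Each incidence of a node $v$ with such a cell $c$ has an element $h_{vc}\in H$, whose sign records whether the two orientations agree. A link $uv$ of $c$ has value $h_{uc}h_{vc}^{-1}$. A virtual link has the value of its path, with the sign comparing the orientations at its ends. All side links and all contractible closed walks have value in $N$.
\item The nodes of each cell are joined to nodes on $\partial\Sigma$ by disjoint paths of the skeleton.
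\end{enumerate}
\end{definition}

The \emph{gaps} are the components that remain of $\partial\Sigma$ when the interiors of the sides are removed. The nodes in gaps are \emph{root nodes}.

We identify a painting with the following graph. Switch the label of each cell $c$ at each node $v$ by the $\Gamma$-coordinate of $h_{vc}$, form a chain along each side, and glue everything at the nodes and apexes. The roots are the root nodes, the apexes, and the ends of the tracks. Disjoint trees in the skeleton give disjoint trees in this graph, with the same values, that avoid the tracks.

We call one scheme \emph{simpler} than another by comparing the following, in order:
\begin{enumerate}[(1)]
\item $|H|+|N|$,
\item the set $\cC$,
\item the set of maximal side types,
\item the Euler genus, and then the number of cuffs,
\item the multiset of side types.
\end{enumerate}
Here the tame sets smaller than a given one are its proper lower sets, and (3) and (5) use the multiset order. This order on schemes is well-founded.

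A \emph{normal set} is a finite union of arcs that meets the cells only in nodes. It has \emph{size at most $t$} if it is a union of at most $t$ arcs and contains at most $t$ nodes. A \emph{curve} is a normal arc meeting $\partial\Sigma$ exactly in its ends, or a normal simple closed curve meeting $\partial\Sigma$ in at most one point. \emph{Distance} is the least number of nodes on a connecting normal arc. Cutting along a normal set gives paintings in which the copies of its nodes are new root nodes, and gluing these recovers the original.

A \emph{focus} of order $k$ assigns to each normal set $F$ of size at most $k$ a component $\beta(F)$ of $\Sigma-(F\cup\partial\Sigma)$. We also regard $\beta(F)$ as a painting. We require that it have at least two cells, and that $\beta(F')\subseteq\beta(F)$ when $F\subseteq F'$. A \emph{$t$-hull} is a component of $\Sigma-\beta(F)$ for some $F$ of size at most $t$.

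The focus is \emph{full} if a regular neighborhood of each hull is a disc or a collar. This is automatic when $\Sigma$ is a disc. For a full focus, each curve of size at most $k$ has an \emph{inside}, namely its closed side away from $\beta$. The focus is \emph{rooted} if no inside has more root nodes than its curve has nodes.

We next show how to move a neighborhood of the boundary into the sides. Work in a painting $\beta(F)$. The \emph{level} of a node or face is its distance from the boundary, except that a triangular cell has the least level of its nodes. A \emph{$d$-region} is a maximal union of faces of level at least $d$ that is connected across links.

A \emph{rectangle} at a $d$-region is a disc outside the region with the following boundary. Its top is a boundary link $uv$ of the region. It has shortest arcs from $u$ and $v$ to the boundary of $\beta(F)$, which may merge. Its bottom is an interval of a side or gap. A \emph{run} is a sequence of rectangles in which consecutive ones share an arc, the tops form a path, and the bottoms lie in a single side or gap.

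\begin{lemma}\label{peel}
Fix a scheme and integers $d\ge2$, $t$, and $m$. Consider a painting with a focus of sufficiently large order, and let $F$ have size at most $t$. Then $\beta(F)$ has a $d$-region $\Sigma'$ so that
\begin{enumerate}[(i)]
\item $\Sigma$ is the union of $\Sigma'$, boundedly many runs, and a remainder cut off by a normal set of bounded size, and
\item $\Sigma'$ meets $\beta(F')$ for each $F'$ of size at most $m$.
\end{enumerate}
The bounds in (i) depend only on $d$, $t$, $\Sigma$, and the number of sides.
\end{lemma}
\begin{proof}
Call each $d$-region, together with the cells bordering it, an \emph{island}. Regard each other cell as an island as well. The rest of $\beta(F)$ retracts onto a normal graph $Y$, together with the boundary. We can choose $Y$ to contain a spanning forest $T$ of shortest arcs to the boundary. Each edge $e$ of $Y-T$ forms a normal set $F_e$ of bounded size with two paths of $T$.

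Join the islands across the edges of $Y-T$. The resulting graph is connected, and by Euler's formula it has bounded cycle rank. Choose a spanning tree, and let $F_0$ be the union of $F$ and the sets $F_e$ for the unused edges. For each edge $e$ of this tree, $F_0\cup F_e$ separates the islands on the two sides of $e$. Direct $e$ towards $\beta(F_0\cup F_e)$, and choose a sink.

Cut the complement of the sink along $F_0$ and along the paths of $T$ from the boundary of the sink. Only boundedly many nodes occur twice on this boundary, since such nodes give independent homology classes. By Euler's formula, all but boundedly many of the parts are rectangles, and the other parts have boundedly many boundary links in total. This gives (i). Each part lies in boundedly many branches of the directed tree at the sink, so it misses $\beta(F'')$ for some $F''$ of bounded size.

Suppose that $\beta(F')$ misses the sink. After enlarging $F'$, we may assume that $\beta(F')$ lies in one run. For each cross arc $\gamma$ of the run, $\beta(F'\cup\gamma)$ lies on one side of $\gamma$. So two consecutive arcs confine the focus to one rectangle, a contradiction. The same argument shows that the sink is not a single cell, and that its $d$-region satisfies (ii).
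\end{proof}

We call $\Sigma'$ a \emph{core} of depth $d$. Each cross arc of a rectangle has $d-1$ nodes besides its top node, and every cut from top to bottom has at least this many. By the planar form of Menger's theorem, $d-1$ disjoint paths cross the rectangle and avoid its top nodes.

Move the rectangles that contain root nodes into the remainder. We then obtain the \emph{peeled painting} on $\Sigma'$. Its sides are the tops of the runs, and its pieces are the graphs of the rectangles. Its tracks are the old tracks and the $d-1$ new paths. A top link becomes virtual if its cell lies in the rectangle. Switching along the new sides and tracks gives (c), and (d) is inherited. Whenever we use this construction, we must show that the new side types are tame.

For the rest of this section, we consider a sequence of paintings for one scheme, with connected skeletons and full foci of unbounded order. Cores are understood to have bounded $t$ and $d$.

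\begin{lemma}\label{zones}
For each $t$ and each bounded set of points, some core misses every $t$-hull that contains a cuff or one of the points.
\end{lemma}
\begin{proof}
For each cuff and each of the points, choose a $t$-hull that contains it and has as many nodes as possible. Cut off these hulls, and take a core of depth greater than $t+1$. By maximality, each frontier curve of any other hull under consideration meets $\partial\Sigma$ or a chosen hull. So the core misses that curve. By Lemma \ref{peel}(ii), it misses the inside as well.
\end{proof}

A \emph{spot} is a closed disc bounded by a cycle of the skeleton. By (d), the skeleton within a spot is $2$-connected. Two or more spots are \emph{$d$-isolated} if none lies in a $d$-hull, and each is surrounded by $d$ disjoint concentric cycles, where the outermost cycles bound disjoint discs that miss $\partial\Sigma$. None of these cycles lies in a $d$-hull, since otherwise one of the spots would. So a $(d-1)$-hull that meets one of the spots lies within its surrounding disc.

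Spots of a given kind are \emph{abundant} if, for all $n$ and $d$, there are $n$ such spots that are $d$-isolated.

\begin{lemma}\label{abundant}
For each set $X$ of points, either some core misses $X$, or the spots meeting $X$ are abundant.
\end{lemma}
\begin{proof}
Call two points \emph{near} if they lie in a common hull of bounded size. This is an equivalence relation on sequences of points. Suppose that $X$ meets only finitely many classes. By diagonalization, one size suffices for all of $X$, and Lemma \ref{zones} applies.

Otherwise, choose $n$ points of $X$, no two of them near each other and none near a cuff. For each, cut out a $d$-hull that contains it and has as many nodes as possible. Take the cores of depths $2,\dots,d+2$. Every point outside such a core is near a chosen point or a cuff. So the complementary component containing a chosen point contains no other chosen point and no cuff. Its closed curves are generated by curves lying in bounded hulls, and these hulls are discs. Hence the component is a disc. Its boundaries at the successive depths are disjoint concentric cycles. The first of them encloses more nodes than the chosen hull, so it bounds a spot lying in no $d$-hull.
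\end{proof}

Spots found in this way for finitely many sets $X$ can be chosen jointly $d$-isolated. They can also be combined with the spots of one further abundant kind. To do this, choose the points first. Then take many of the further spots, with a much larger isolation parameter, and discard those whose surrounding discs contain a chosen point.

\section{The Local Theorem}

In this section we show that a painting either contains a given painting as a minor, or is simpler near its focus.

A painting is \emph{filling} if its skeleton is connected and carries the fundamental group of $\Sigma$. By (c), the link values modulo $N$ then define a principal $H/N$-covering $\widetilde\Sigma$ of $\Sigma$. Each node and each non-virtual cell has a preferred lift, and the signs orient $\widetilde\Sigma$ so that the preferred lifts are positively oriented. The preferred points over the nodes of a side lie on a single lift of that side.

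Two filling paintings for one scheme are \emph{similar} if some homeomorphism matches their sides and root nodes, and lifts to an isomorphism of the oriented coverings that matches the preferred points over the root nodes. For a fixed number of root nodes there are finitely many similarity classes.

A core has \emph{smaller groups} if, after switching, its links have values in $H'$ and its contractible closed walks have values in $N'$. Here $N'\trianglelefteq H'\le H$, $N'\le N$, and $(H',N')\ne(H,N)$.

Fix a filling painting $P_0$. A focus is \emph{$t$-poor} if one of the following holds for some $F$ of size at most $t$.
\begin{enumerate}[(P1)]
\item Some core of $\beta(F)$ of depth at most $t$ has smaller groups, or has no cell label above $\omega$, for some cell label $\omega$ of $P_0$.
\item There is a side $S$ so that each side of $\beta(F)$ within $S$ has no piece above $\omega$, for some piece $\omega$ on the corresponding side of $P_0$. The piece $\omega$ may depend on the side of $\beta(F)$.
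\end{enumerate}

\begin{theorem}\label{local}
There is an integer $t$ with the following property. If $P$ is similar to $P_0$ and $P_0\not\le P$, then every full rooted focus of $P$ of sufficiently large order is $t$-poor.
\end{theorem}

Suppose otherwise. For the rest of the section, $P$ denotes a sequence of counterexamples, with foci of unbounded order that are not $t$-poor for any bounded $t$. We use the following special case of the results in \cite[Sections 6 and 7]{RS7}.

\begin{theorem}[Robertson, Seymour]\label{rs7}
For each surface $\Sigma$ with at least three cuffs and each $n$, there is an integer $v$ with the following property. Let $G$ be drawn in $\Sigma$, meeting $\partial\Sigma$ only in at most $n$ vertices, called terminals. Suppose that
\begin{enumerate}[(i)]
\item every connected normal set of size at most $v$ lies in a collar, and
\item every normal simple closed curve surrounding a cuff has at least as many vertices as that cuff has terminals.
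\end{enumerate}
Then for each forest $\Phi$ in $\Sigma$ that meets $\partial\Sigma$ only in terminals, there are a homeomorphism $h$ fixing $\partial\Sigma$ pointwise and a forest in $G$ that joins the same terminals as $h(\Phi)$, by homotopic paths.
\end{theorem}

We apply this theorem as follows. Take a bounded family of at least three spots that are $d$-isolated for a sufficiently large $d$. In each spot make one hole, of either of two kinds. We may remove a cell and take its nodes as terminals. Or we may remove the whole spot except for two terminals on its boundary, chosen by (d) to have disjoint paths outwards to $\partial\Sigma$.

On the old cuffs we choose either no terminals, or the root nodes together with the ends of boundedly many side links. In the second case, each stretch of a side before, between, or after the chosen links must be \emph{long}. This means that it has a link in $\beta(F)$ for every bounded $F$. Finally, enlarge the surface slightly along the old cuffs, except at the terminals. Call the result $\Sigma^-$.

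\begin{lemma}\label{route}
Fix finitely many graphs $\Phi_j$ drawn in $\Sigma^-$ that meet its boundary only in terminals. There is one homeomorphism $h$, fixing the boundary, so that the skeleton contains a model of each $h(\Phi_j)$ as a rooted minor, drawn in the same way up to homotopy.
\end{lemma}
\begin{proof}
Overlay the graphs, making each crossing a vertex. In the middle of each edge, make a further hole with two terminals. Lemma \ref{abundant}, with $X=\Sigma$, supplies spots for these holes. What remains of the overlay is a forest, so it suffices to check the hypotheses of Theorem \ref{rs7}.

A bounded connected normal set, together with any old cuff that it meets, lies in one hull. If this hull meets a spot, then it lies in the disc surrounding that spot, and this disc gives a collar of the hole. Otherwise the hull has a disc or collar neighborhood that avoids all the spots. This proves (i). At a hole, (ii) follows from the disjoint paths leading outwards from its terminals.

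Now consider a bounded closed curve surrounding an old cuff. Each terminal on this cuff lies on the curve, or in the inside of one of its outermost curves in $\Sigma$. Group these curves when they share an end. No group covers a long stretch. So the terminals covered by a group lie in one gap or are ends of one chosen link. In the first case, the group has enough nodes because the focus is rooted. In the second case, both ends of the group are nodes of the side, and they are distinct if both terminals are covered.
\end{proof}

We next find the discs in which values can be adjusted.

\begin{lemma}\label{groups}
The skeleton has holonomy $H$, and spots with holonomy $N$ are abundant.
\end{lemma}
\begin{proof}
The first assertion holds because no core has smaller groups. By Lemma \ref{abundant}, there is a subgroup $K\le N$ for which spots with holonomy conjugate to $K$ are abundant. Choose $K$ of maximum order. Then there is a constant $d_0$ so that every $d_0$-isolated family of spots with larger holonomy is bounded.

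First suppose that $K$ is normal in $H$ and that $K\ne N$. Consider the disc faces whose boundary walks have value outside $K$. A core missing all of them would have the smaller groups $(H,K)$. So spots containing such faces are abundant. By Lemma \ref{route}, we can surround any number of pairs, each consisting of one such spot and one spot with holonomy $K$, by disjoint systems of concentric cycles. This contradicts the choice of $K$.

It remains to rule out the case in which the normalizer $H'$ of $K$ in $H$ is proper. We will find a core with holonomy in $H'$.

By Lemma \ref{route}, we can draw a cylindrical grid in a disc, with unboundedly many spokes, so that each spoke passes through its own spot with holonomy conjugate to $K$. We take unboundedly many rings inside these spots and unboundedly many outside them. The spots are at unbounded distance from each other. We can draw many such grids within $d_0$-isolated spots, so one of them lies in a disc whose holonomy has order $|K|$. Switch so that this disc is $K$-labeled.

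Let $\Delta$ be the union of the spots on the spokes, the inner parts of the spokes, and the disc bounded by the last inner ring. Let $A$ be the set of nodes at which the spokes leave their spots outwards. A \emph{handle} is an $(A,H')$-path that meets $\Delta$ only in its ends. A \emph{dumbbell} is a handle together with the spots at its ends. A dumbbell is contractible, and its holonomy is generated by $K$ and a different conjugate of $K$. Put $d=4d_0+8$.

\begin{claim}\label{far}
Every family of dumbbells at distance greater than $d$ from each other and from $\partial\Sigma$ is bounded.
\end{claim}
\begin{proof}
Consider an unbounded such family. A \emph{loop} of a dumbbell is a simple closed curve formed by an arc in the dumbbell and a normal arc with at most $d/2$ nodes. Loops of different dumbbells are disjoint. Two loops meet only boundedly many inner rings, inner spokes, and spots. So all but boundedly many of the spots lie in one component of their complement.

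Suppose that unboundedly many dumbbells have non-contractible loops. Then unboundedly many of these loops are parallel, and two of them separate two unbounded sets of spots, a contradiction. In the same way, there is no unbounded chain of dumbbells in which each is enclosed by a loop of the next. So we can pass to an unbounded subfamily in which every loop bounds a disc that contains no other dumbbell.

Now the neighborhood of radius $d_0+2$ of each dumbbell lies in a disc, and these discs can be taken disjoint. The outer boundaries of the successive neighborhoods are concentric cycles. This gives unboundedly many $d_0$-isolated spots with holonomy larger than $K$, a contradiction.
\end{proof}

\begin{claim}\label{kill}
There are an unbounded set $A'\subseteq A$ and a bounded set of points so that every handle with ends in $A'$ passes within bounded distance of $\partial\Sigma$ or of one of the points.
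\end{claim}
\begin{proof}
Suppose not. We only use handles at distance greater than $d$ from $\partial\Sigma$. A \emph{fan} with \emph{center} $p$ is an unbounded family of disjoint dumbbells whose handles pass within distance $d$ of $p$.

Every unbounded family of disjoint dumbbells contains a fan. Indeed, by \ref{far} and Ramsey's theorem, we may assume that every two members are joined by a normal arc with at most $d$ nodes. If there is no fan, then each of these arcs is within distance $d$ of only boundedly many members. In a random subfamily of any fixed size, the arcs then avoid each other and the other members. This gives arbitrarily large complete minors drawn in $\Sigma$, which is impossible.

We construct arbitrarily many mutually disjoint fans, each at distance greater than $3d$ from the centers of the earlier ones. Theorem \ref{pap} gives the first. Given some fans, delete the nodes within distance $3d$ of their centers. For each old handle, take the initial segment that ends just before its first deleted node. We apply Theorem \ref{pap} and Lemma \ref{paths}(ii), with these segments as the trees and their first nodes as $A'$. We obtain $m$ disjoint new handles that meet at most $2m$ segments. Here $m$ is unbounded, but may be taken negligible compared with the size of each old fan.

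In each old fan, unboundedly many segments reach the same deleted ball. Prolong them to its center by non-crossing shortest arcs. All but boundedly many pairs of consecutive prolonged segments bound discs with $\Delta$, and we call these discs \emph{sectors}. Some unbounded sequence of consecutive sectors has no segment met by a new handle and contains no end of a new handle. The new handles avoid the union of these sectors. An old handle starting in this union can leave it only through one of the boundedly many nodes on the two extreme prolongations. So unboundedly many members of each old fan are disjoint from the new dumbbells. Keep these members, and choose a new fan among the new dumbbells.

Now choose one dumbbell from each fan, starting with the last fan. Suppose that we have reached a fan with center $p$. Form its sectors again, this time stopping each handle at its first node within distance $d$ of $p$. The handles chosen so far miss the prolonged segments, so each lies in a single component of their complement. Take an unbounded sequence of consecutive sectors that avoids the dumbbells chosen so far. Choose a member of the fan whose handle stays in the middle third of this sequence.

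Consider a normal arc from this member to one chosen before. It crosses unboundedly many segments or their inner spokes, or it crosses unboundedly many inner rings, or it comes within distance $d$ of $p$. In each case it has more than $d$ nodes. We thus obtain arbitrarily large families as in \ref{far}, a contradiction.
\end{proof}

Delete the neighborhoods given by \ref{kill}, and use Lemma \ref{zones} to take a core $\Sigma'$ that avoids them. No closed curve with at most one node separates two boundary components of $\Sigma'$, since its inside would be one of the excluded hulls. So (d) implies that the skeleton of $\Sigma'$ is $2$-connected.

All but boundedly many rings lie in $\Sigma'$. Choose such a ring $Q$ in the middle of the outer rings. All but boundedly many spokes from $A'$ reach $Q$ without meeting a deleted node. By Lemma \ref{paths}(i), these spokes, the ring $Q$, and the part of $\Sigma'$ outside $Q$ can be switched into $H'$. The spokes and $Q$ are already $K$-labeled, so no switching on $Q$ is needed. The disc inside $Q$ is $K$-labeled too. Hence $\Sigma'$ has the smaller groups $(H',N\cap H')$, a contradiction.
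\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first choose a \emph{target} in $P$ for each side link of $P_0$. Each target must carry a piece above the given one, and the targets must occur in the correct order, with long stretches before, between, and after them.

For a fixed $t$, try to do this greedily along a side, testing stretches only against normal sets of size at most $t$. Suppose that this fails. Then the side splits into boundedly many stretches, each of which either misses $\beta(F)$ for some bounded $F$, or has no piece above one of the required pieces. This gives (P2). So the attempt succeeds for every $t$, and the targets exist.

Since (P1) fails, Lemma \ref{abundant} gives each non-virtual cell of $P_0$ a target cell, in its own spot, with a label at least as large. Switch at the nodes of each target so that its elements $h_{vc}$ agree with those of the cell of $P_0$.

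In the drawing of $P_0$, shrink the non-virtual cells and the side links apart. Replace each node by a star, with one leg for each incidence and one more leg if the node is a root node. On each leg place $|N|$ small discs. Lemma \ref{groups} provides spots with holonomy $N$ as targets for these discs. Choose all the spots jointly isolated, and switch so that these last spots are $N$-labeled.

Transfer this drawing to the surface of $P$ by a similarity, and slide the side links onto their targets. The covering is connected, because the holonomy is $H$. So we can move each cell and each small disc onto its target along a path whose lift joins their preferred lifts. The orientations of a cell and its target then agree, and a rotation matches their nodes.

The stars now form a forest $\Phi$ in $\Sigma^-$. It is \emph{level}, meaning that each of its trees has a lift through the preferred points over all its terminals. Up to isomorphism, $\Sigma^-$ has finitely many $H/N$-coverings with preferred points over the terminals. For each one that admits a level forest joining the same terminals as $\Phi$, fix such a forest. Apply Lemma \ref{route} to this list. The pullback of our covering under $h$ admits the level forest $h^{-1}(\Phi)$, so the list contains a forest for it. Hence the skeleton contains a level forest joining the same terminals as $\Phi$.

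It remains to correct the value of each leg by an element of $N$. Switch so that one route through its $|N|$ spots is identity-labeled. Let $T_j\ni1$ be the set of values of the paths between the two terminals in the $j$th spot. By Lemma \ref{paths}(i), $T_j$ generates $N$. So multiplication by $T_j$ enlarges every nonempty proper subset of $N$, and $T_1\cdots T_{|N|}=N$.

We can therefore complete each star to a tree that becomes identity-labeled after switching away from the root nodes and the nodes of the target cells and links. Together with the tracks and the models within the targets, these trees show that $P_0\le P$. This is a contradiction.
\end{proof}

\section{The Reduction to Tangles}

In this section we find tangles whose relevant small sides form a tame set. We work in two settings at once.
\begin{enumerate}[(A)]
\item The objects are graphs, and $\Omega$ is well-quasi-ordered. The cells are the edges and marks, and the nodes are the vertices.
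\item The objects are paintings for one scheme, in which $\Sigma$ is a disc with at most one side. Each side piece belongs to the cell containing its link.
\end{enumerate}

Let $E$ be the set of cells, and add an element $e_0$ incident with the root nodes. For $A\subseteq E\cup\{e_0\}$, let $\partial A$ be the set of nodes incident with both $A$ and its complement. The \emph{order} $\lambda(A)=|\partial A|$ is symmetric and submodular. We regard each $A\subseteq E$ as a graph rooted at $\partial A$, and in setting (B) also at the apexes and the ends of its tracks.

A \emph{tangle} of order $k$ declares each set of order less than $k$ either \emph{big} or \emph{small}. Complementary sets have opposite status, every three big sets meet, and singletons are small. A tangle in an object with $r$ root nodes is \emph{rooted} if no big subset of $E$ has order less than $r$. A set $A$ is \emph{tied} to a set $Z$ of nodes if disjoint paths, using no cell of $A$, join all the nodes of $\partial A$ to $Z$.

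\begin{lemma}\label{link}
For each $m$ there is a $t$ with the following property. Let $A_0\subseteq\dots\subseteq A_n\subseteq E$ have order $m$, and suppose that no set between $A_0$ and $A_n$ has smaller order. Then $A_{j-1}\le A_j$, up to switching and reordering roots, for all but at most $t$ values of $j$.
\end{lemma}
\begin{proof}
By Menger's theorem, $m$ disjoint paths join $\partial A_0$ to $\partial A_n$ through $A_n-A_0$. This settles setting (A). In setting (B), the tracks also extend whenever each side interval of $A_j$ contains exactly one side interval of $A_{j-1}$.

Suppose that some interval contains two. Then the side has a subpath in $A_j-A_{j-1}$ that joins two of the $m$ paths and is internally disjoint from all of them. This happens at most twice for each pair of paths, since three such subpaths would form a $K_{3,3}$-minor with the two paths and a point outside the disc. At every other exceptional step, the number of intervals increases with $j$. That number is always at most $m$, so the lemma follows.
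\end{proof}

The next lemma is a form of the lemma on trees from \cite{RS4}, proved by Nash-Williams' method. Let $\prec$ be a relation on sets of cells so that $B\prec R$ implies $B\subsetneq R$. A family $\cF$ is \emph{nearly closed} if the predecessors of its members that lie outside $\cF$ form a tame set.

\begin{lemma}\label{tree}
Let $\cF$ be a nearly closed family of sets of bounded order that is not tame. Suppose that whenever $A_0\prec\dots\prec A_n$ in $\cF$ and $\lambda(A_0)=\lambda(A_n)\le\lambda(A_j)$ for all $j$, no set between $A_0$ and $A_n$ has smaller order. Then $\cF$ contains a bad sequence whose predecessors form a tame set.
\end{lemma}
\begin{proof}
We use the weaker order of Lemma \ref{glue}(i). Pass to a nearly closed subfamily that is not tame and whose minimum order $m$ is as large as possible. Its members of order $m$ are not tame, since otherwise we could remove them.

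Define the \emph{depth} of such a member $R$ as follows. Take a $\prec$-chain in the family that ends at $R$, and list some of its terms of order $m$, ending with $R$. Count the steps of this list that are not comparisons, and maximize over all choices. By Lemma \ref{link}, the depth is bounded. Take the least depth at which the members of order $m$ are not tame. Choose a bad sequence $R_1,R_2,\dots$ of such members, each as small as possible given the earlier ones.

Let $\cF'$ consist of the members from which a nontrivial chain in the family leads to some $R_i$. A member of $\cF'$ of order $m$ either has smaller depth, or has the same depth and is below its $R_i$. A bad sequence of the latter kind could be spliced with an initial segment of $(R_i)$, contrary to minimality. So the members of $\cF'$ of order $m$ are tame. The remaining members form a nearly closed family with larger minimum order, so they are tame as well. Hence the predecessors of the $R_i$ are tame.
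\end{proof}

\begin{proposition}\label{tangle}
Consider a bad sequence with $r$ root nodes, where $r$ is as small as possible in the given setting, and let $k>r$. There is a sequence of its terms, with rooted tangles of order $k$, that has the following property.

For every choice of a bounded set $Z$ of nodes, there is a set $Y\subseteq E$ of bounded order so that the graphs $Y$ lie in no tame set, while the graphs $A\cap Y$, for all small $A\subseteq E$ tied to $Z$, lie in one tame set.
\end{proposition}
\begin{proof}
Give the cells positive weights with total less than $1$ and distinct subset sums. For $A\subseteq E$, let $w(A)$ be $\lambda(A)$ plus the weight of $A$, and give the complement of $A$ the same value. Then $w$ is submodular. We treat the family of sets containing $e_0$ as one more tangle, $\cT_0$. The \emph{atom} of two distinct tangles is the subset of $E$ that is big in exactly one of them and minimizes $w$.

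As in \cite{RS10}, any two atoms are nested or disjoint. To see this, let $A$ and $B$ be atoms with $w(B)<w(A)$. Then $B$ does not distinguish the pair defining $A$. Replace $A$ and $B$ by their complements as needed, so that $B$ is small in that pair, and both sets are big in one tangle of the pair defining $B$. Then $w(A\cap B)\ge w(B)$, and so $w(A\cup B)\le w(A)$. This forces $B\subseteq A$.

\begin{claim}\label{width}
Consider sets $A$ of bounded order, each partitioned into single cells and atoms from a fixed tame set. These sets are tame, except for those with a tangle of order $k$ in which every part is small and every superset of $A$ of order less than $k$ is big. This tangle can be chosen so that two sets have the same status if they meet $A$ in the same union of parts.
\end{claim}
\begin{proof}
On the set of parts of $A$, consider the function that counts the nodes shared by a union of parts and the rest of $A$. Suppose first that this function has a tangle of order $k$.

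For each atom $B$ among the parts, let $\cT_B$ be the member of a defining pair in which $B$ is big. Given a set $C$ of order less than $k$, add $B$ to $C$ if $C$ is big in $\cT_B$, and remove $B$ from $C$ otherwise. In the first case $\lambda(B\cap C)\ge\lambda(B)$, so the order of $C$ does not increase. The second case is symmetric. Neither operation changes the status of $C$ in the tangle of another part. Do this for all $B$, and declare $C$ big if the parts in the resulting set form a big set. This gives the required tangle.

If there is no tangle on the parts, then the branch-width is less than $k$ \cite{RS10}. So $\lambda$, as a function on the parts and the complement of $A$, has bounded branch-width. By \cite{GGW02}, it has a \emph{linked} branch-decomposition of bounded width. This means that the least order of a set between two nested displayed sets is attained by a displayed set. Apply Lemma \ref{tree} to the displayed subsets of the sets $A$, with $\prec$ the child relation. Each of them is a part or the union of its two children. So no bad sequence has tame predecessors, and the displayed sets are tame.
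\end{proof}

\begin{claim}\label{low}
The atoms of order less than $r$ are tame.
\end{claim}
\begin{proof}
In setting (A) this follows from the choice of $r$. In setting (B), draw $e_0$ outside the disc, along the gap. For an atom $A$, group the elements into classes connected through nodes outside $\partial A$. Each tangle has one big class. By minimality, $A$ is a single class, and another class is incident with all of $\partial A$. So $A$ can be drawn in a disc with $\partial A$ on its boundary. At most two nodes of $\partial A$ lie on the side, since otherwise we obtain a planar $K_{3,3}$-minor. Thus $A$ is a painting in a disc with at most one side and fewer than $r$ root nodes. If the given scheme has a side, we assume here that the corresponding scheme without it gives tame sets; this will be part of our induction hypothesis.
\end{proof}

For atoms, write $B\prec R$ if $B\subsetneq R$ and no atom $C$ with $B\subseteq C\subsetneq R$ has smaller order than $B$. Let $\cF$ consist of the atoms contained in no atom of order less than $r$. By \ref{low}, $\cF$ is nearly closed. Every genuine tangle makes its atom with $\cT_0$ big. So if $\cF$ were tame, then \ref{width}, applied to $E$ and the maximal atoms, would show that the original sequence is tame. Hence $\cF$ is not tame.

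We check the remaining hypothesis of Lemma \ref{tree}. Given a chain as in that lemma, no atom between $A_0$ and $A_n$ has smaller order. Suppose that some other set between them does. From the pairs defining $A_0$ and $A_n$, take the tangle making $A_0$ big and the tangle making $A_n$ small. Their atom has smaller order, so it distinguishes neither defining pair. Since atoms do not cross, it lies between $A_0$ and $A_n$, a contradiction.

So $\cF$ contains a bad sequence $R$ with tame predecessors. Call the maximal atoms properly contained in $R$ its \emph{children}. Some tangle $\cT$ makes $R$ big and all its children small. Otherwise, the pair defining the heaviest of these atoms would also be distinguished by a lighter one. The atom of $\cT$ and $\cT_0$ contains $R$, so $\cT$ is rooted.

Given $Z$, obtain $Y$ from $R$ by removing each child $C$ that has a node of $Z$ outside $\partial C$. There are boundedly many such children, and they are tame. So $Y$ has bounded order and lies in no tame set.

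Let $A$ be small and tied to $Z$. Partition $A\cap Y$ into the maximal predecessors of $R$ that it contains, together with single cells. By \ref{width}, it suffices to show that there is no tangle $\cT'$ as in that claim. Such a tangle makes $A$ and $R$ big. So the atom $B$ of $\cT$ and $\cT'$ is big in $\cT'$, satisfies $B\prec R$, and lies in a child $C\subseteq Y$.

The paths tying $A$ to $Z$ show that $A\cap C$ is tied to $\partial C$. Therefore $\lambda((A\cap C)\cup B)\ge\lambda(A\cap C)$, and submodularity gives $\lambda(A\cap B)\le\lambda(B)$. No part contains $B$, so $A\cap B$ is a union of parts and is big in $\cT'$. By the minimality of $w(B)$, we have $B\subseteq A$. But then $B$ lies in a part, a contradiction.
\end{proof}

We will use Proposition \ref{tangle} mainly through the next lemma. A \emph{sketch} is a painting whose cell labels and side types are not required to be tame.

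\begin{lemma}\label{assemble}
Suppose that each object given by Proposition \ref{tangle} is obtained by gluing a small set to a sketch. Suppose that the sketch has a fixed surface and boundedly many roots, and that each of its side pieces is a small set. In setting (B), suppose that its non-virtual cells are cells of the object. In setting (A), suppose that they are small and tied to the roots of the sketch, and that its groups are $(\Gamma\times\{\pm1\},\Gamma\times\{1\})$.

Then there is a bad sequence of paintings, with boundedly many roots, for a scheme with the groups of the sketch. In setting (B), their cell labels are among those of the sketches.
\end{lemma}
\begin{proof}
Let $Z$ consist of the nodes of the object that are roots of the sketch or of the object. The tracks and the sides tie every side piece to $Z$. Take $Y$ from Proposition \ref{tangle}, and put $S=Z\cup\partial Y$. The intersections with $Y$ of the glued small set, the side pieces, and the cells all lie in one tame set.

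Set aside the cells that have a member of $S$ in their interior, together with their side pieces. Each member of $S$ lies in an interval of the pieces along each side; set aside the first and last pieces of each such interval. We have set aside boundedly many objects.

Along each remaining stretch of a side, each track is contained in $Y$, is disjoint from $Y$, or is a single vertex. Likewise, the side itself is contained in $Y$ or disjoint from it. So the intersection of the stretch with $Y$ is a side with a tame type, or a chain of tame pieces.

In setting (A), intersect each remaining cell with $Y$. If it no longer contains a tree with its nodes as leaves, split it at the nodes and apexes into connected parts. These parts have at most two nodes and can be drawn in place of the cell. They are tame, since they arise from small sets tied to $Z$. The parts with no node form a chain with no tracks.

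Finally, make root nodes of the nodes in $S$ and the nodes of the objects set aside, making a small hole next to each if necessary. Condition (d) is inherited. Thus $Y$ is obtained by gluing boundedly many tame graphs to a painting. Since $Y$ lies in no tame set, neither does this painting.
\end{proof}

\section{The Surface Theorem}

\begin{theorem}\label{surface}
For each scheme, the paintings with a bounded number of root nodes form a tame set.
\end{theorem}
\begin{proof}
Let $\chi$ be a simplest scheme for which this fails.

\begin{claim}
The surface of $\chi$ is not a disc with at most one side.
\end{claim}
\begin{proof}
Otherwise, take a bad sequence with as few root nodes as possible. We may assume that its skeletons are connected and its terms are similar. Remove the first term $P_0$, and apply Proposition \ref{tangle} to the rest, with $k$ large. Each tangle defines a full rooted focus, in which $\beta(F)$ is the component whose cells form a big set. By Theorem \ref{local}, this focus is $t$-poor, where $t$ does not depend on $k$.

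If (P1) holds, apply Lemma \ref{assemble} to the peeled paintings. This gives a bad sequence for a scheme that is simpler by (1) or (2), a contradiction.

If (P2) holds, let $Z$ consist of the root nodes and the nodes of $F$. The part of $Y$ outside $\beta(F)$ is tame. The part inside is a painting, possibly with more cuffs, in which every side type is smaller than the original one. Its scheme is simpler by (3). So $Y$ is tame, a contradiction.
\end{proof}

A \emph{crosscut} is a curve that cuts a painting for $\chi$ into two paintings for $\chi$, each with a cell. Crosscuts exist only for a disc with two sides and for an annulus with none.

Let $\cP_0$ be a set of paintings for $\chi$ with boundedly many root nodes. Obtain $\cP_{m+1}$ by cutting the members of $\cP_m$ along crosscuts with $m$ nodes for as long as possible. Then the members of $\cP_m$ have no crosscut with fewer than $m$ nodes. By Menger's theorem, $m$ disjoint paths cross each part that lies between two of the new cuts. So each member of $\cP_m$ consists of a chain and at most two end parts. Therefore, if $\cP_{m+1}$ is tame, then so is $\cP_m$.

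It follows that there is a bad sequence in which every crosscut has at least as many nodes as each gap. Choose such a sequence with as few root nodes as possible. We may assume that no curve cuts off a simpler painting, or one without cells, that has more root nodes than the curve has nodes. We may also assume that the terms are filling and similar. Hence every full focus of a term is rooted, provided that each $\beta(F)$ has a link from every side. Remove the first term $P_0$, and let $\cP_0$ be the set of remaining terms. We will show that $\cP_k$ is tame for large $k$, a contradiction.

Say that a member $Q$ of $\cP_k$ \emph{decomposes} if it can be cut into simpler paintings and single cells along a normal set whose size is bounded in terms of $k$. The members that decompose form a tame set. Suppose that $Q$ does not decompose.

\begin{claim}\label{solid}
There is a full focus of $Q$ of order $k-1$ so that each $\beta(F)$ has a link from every side, and the rest of $Q$ is a union of boundedly many simpler paintings.
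\end{claim}
\begin{proof}
Let $S$ be a set of fewer than $k$ nodes, and consider the curves whose nodes lie in $S$. Cutting along a curve that cuts off no disc or collar simplifies the surface. So each of our curves cuts off a disc or collar. As $Q$ does not decompose, one of the two parts has a link from every side and carries the topology of $\Sigma$. As the curve is not a crosscut, the other part is simpler or has no cells. Call this other part the inside.

Suppose that two insides overlap. Then their union lies in the inside of one of its frontier curves. For otherwise, the two insides and the insides of these frontier curves would cover $Q$, and cutting along the two given curves would decompose $Q$. So the maximal insides may be taken with disjoint interiors.

At least two cells lie outside all of them, and so does a link of each side, again because $Q$ does not decompose. If the nodes of $F$ form the set $S$, then these cells lie in one component of the complement of $F$. Let $\beta(F)$ be this component. The rule is monotone, and the rest of $Q$ consists of the insides of the frontier curves of $\beta(F)$.
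\end{proof}

This focus induces a full rooted focus of the term of $\cP_0$ from which $Q$ was cut. By Theorem \ref{local}, the induced focus is $t$-poor. Levels in $Q$ are at most the levels in that term. So, by Lemma \ref{peel}(ii), each core of $Q$ lies in the corresponding core of that term. Hence the focus of $Q$ is $t'$-poor, where $t'$ does not depend on $k$.

Suppose that (P1) holds. The rectangles are paintings in discs with at most one side, so they are tame. Thus the peeled painting belongs to a simpler scheme. By \ref{solid}, the complement of the core and its runs is a union of boundedly many simpler paintings.

Suppose that (P2) holds for the side $S$. Cut off only those insides of frontier curves of $\beta(F)$ that meet $S$. These are simpler paintings. The cuts replace $S$ by sides of smaller types, they at most shorten the other sides, and they preserve the surface. So what remains is also simpler.

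In both cases $Q$ is obtained by gluing boundedly many paintings, drawn from finitely many simpler schemes. Thus $\cP_k$ is tame.
\end{proof}

\section{The Main Theorem}

In this section we work in setting (A), with a sequence of graphs that have boundedly many roots and tangles of unbounded order. We now view separations as pairs of vertex sets.

A set $S$ of vertices is \emph{independent} if it lies on the small side of no separation of order less than $|S|$. By submodularity, there is then a largest small side of order $|S|$ that contains $S$. Adding any vertex outside this side keeps $S$ independent.

A \emph{clique} is a family of disjoint, pairwise adjacent trees. The tangle \emph{controls} a clique with $n$ trees if no small side of order less than $n$ contains one of the trees away from the separator. For $H\le\Gamma$, a clique is an \emph{$H$-clique} if, after switching, its trees are identity-labeled and every two of them are joined by edges with all labels in $H$.

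The first lemma is a variant of a standard one from \cite{RS13}.

\begin{lemma}\label{rooting}
Consider a clique with more than $2|S|$ trees. Call a separation $(U,U')$ an \emph{$S$-cut} if $S\subseteq U$ and some tree misses $U$. Suppose that no $S$-cut has order less than $|S|$. Then, after discarding at most $|S|$ trees, there are disjoint paths from all vertices of $S$ to distinct remaining trees that meet the remaining trees only in their last vertices.
\end{lemma}
\begin{proof}
Contract tree edges for as long as no $S$-cut of order less than $|S|$ arises. A tree that meets $U$ also meets the separator of the $S$-cut. So, by submodularity, there is an $S$-cut of order $|S|$ whose side $U$ contains that of every other. Each uncontracted tree edge has both ends in the separator of an $S$-cut of this order, so it lies in $U$. Discard the trees that meet $U$. The others are single vertices, and Menger's theorem gives the paths.
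\end{proof}

For abelian groups, the next lemma is essentially due to Geelen and Gerards \cite{GG}.

\begin{lemma}\label{clique}
Suppose that the tangle controls unbounded cliques, but not unbounded $\Gamma$-cliques. Then there are a bounded set $Z$ containing the roots, and a connected subgraph $F$ of $G-Z$ whose labels can be switched into a proper subgroup of $\Gamma$. The marks and the edges outside $F$ can be partitioned into small sets $A_v$, for $v\in V(F)$, with $\partial A_v\subseteq Z\cup\{v\}$.
\end{lemma}
\begin{proof}
Switch the trees of a clique to the identity. By Ramsey's theorem, we may assume that edges with one fixed label lead from each tree to all later trees. Switch the second half of the trees by this label, and merge them in pairs with the first half. This gives unbounded controlled $\{1\}$-cliques. Let $H$ be maximal so that the tangle controls unbounded $H$-cliques, and take one with trees $T_1,\dots,T_n$.

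Fix an identity edge between every two trees. Choose $a_i\in T_i$ so that no component of $T_i-a_i$ is incident with more than $n/2$ of these edges. Let $A=\{a_1,\dots,a_n\}$.

Suppose that there are $m$ disjoint $(A,H)$-paths with $m$ unbounded. We may assume that $m\le n/10$ and, by Lemma \ref{paths}(ii), that the paths meet only $2m$ trees. Contract each other tree to a vertex, and let $A'$ be the set of these vertices.

We claim that no bounded set $Z'$ meets every $(A',H)$-path. Given such a set, choose one of the $m$ paths so that $Z'$ misses it and both of its end trees. By the choice of the $a_i$, each end of this path lies on an identity-labeled path that joins two vertices of $A'$ and avoids $Z'$. Lemma \ref{paths}(i) then shows that the chosen path has value in $H$, a contradiction.

By Theorem \ref{pap}, there are unboundedly many disjoint paths between vertices of $A'$, with no internal vertices in $A'$ and with a common value $g\notin H$. Each element of $\langle H,g\rangle$ is the value of a path formed from at most $|\Gamma|$ of these paths and some clique edges. Join every two of unboundedly many of the contracted trees by internally disjoint paths with all these values, and absorb the interiors of the paths into the trees. This gives unbounded controlled $\langle H,g\rangle$-cliques, a contradiction.

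So some bounded set $Z$, which we may take to contain the roots, meets every $(A,H)$-path. Let $F$ be the union of the paths in $G-Z$ between those $a_i$ whose trees miss $Z$. By Lemma \ref{paths}(i), $F$ can be switched into $H$, and the rest of $G-Z$ is attached to $F$ at single vertices. Let $A_v$ consist of everything attached at $v$, including the edges to $Z$. Add the parts attached only to $Z$ to one of these sets. Each $A_v$ misses all but boundedly many trees, so it is small.
\end{proof}

When there are no large cliques, we use the structure theorem \cite[(3.1)]{RS16}; see also \cite[Theorem 1]{DKMW}.

\begin{theorem}[Robertson, Seymour]\label{rs16}
For each $p$ there is an $\alpha$ with the following property. Suppose that a tangle of sufficiently large order in $G$ controls no clique with $p$ trees. Then, for some set $Z$ of at most $\alpha$ vertices, $G-Z$ is the edge-disjoint union of
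\begin{itemize}
\item a graph drawn in a surface of Euler genus at most $\alpha$,
\item subgraphs attached to this drawing at no more than three vertices each, along discs in its faces that have disjoint interiors, and
\item at most $\alpha$ disjoint vortices, each attached at the vertices $w_1,\dots,w_n$ along one cuff, and each having a path-decomposition of adhesion at most $\alpha$ whose $j$th bag contains $w_j$.
\end{itemize}
These parts meet only in vertices of the drawing. Each of the attached subgraphs, and each bag, is small.
\end{theorem}

The idea of making vortices linked by enlarging them appears in \cite{RS17,DKMW}.

\begin{lemma}\label{sketch}
If the tangle does not control unbounded cliques, then $G$ is obtained by gluing a small set to a sketch as in Lemma \ref{assemble}.
\end{lemma}
\begin{proof}
Apply Theorem \ref{rs16}, treating marks as loops. Take $Z$ and the roots as apexes, and make a hole if there is no cuff. The drawn edges and the attached subgraphs become cells. We split an attached subgraph into its connected parts if it has no tree with its nodes as leaves. The parts with no node form a small set. A bounded normal set meets the cuffs in boundedly many points, so the tangle defines a focus.

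Put $d=2\alpha+5$ and apply Lemma \ref{peel}, whose proof uses only the drawing and the focus. The remainder, with its bags, is small. Add to each run the bags along its bottom. Make apexes of the adhesion sets and the nodes of level one at the two ends of each run. There are still $d-1$ disjoint paths between the other nodes of its two end arcs.

In any such linkage through the run and its bags, the path starting at the top cannot reach the cuff. If it first did so at $w_j$, then the other $d-2$ paths would all pass through the two adhesion sets of the $j$th bag. Choose the linkage so that the region below its top path $Q$ is minimal.

No linkage in this region avoids a node of $Q$. So Menger's theorem gives a cut of order $d-1$ through each node of $Q$, and by submodularity we can take these cuts nested. Make $Q$ a side. The parts between consecutive cuts are its pieces, and the other paths of the linkage are its tracks. A link of $Q$ is virtual if its cell lies below $Q$. Each piece has bounded order and lies in one run, so it is small by the last paragraph of the proof of Lemma \ref{peel}.

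It remains to tie the cells to the roots. Assign each side piece to the cell of its link. Bounded separations of the skeleton then give bounded separations of $G$, so the skeleton inherits a tangle. Choose three nodes that are independent in this tangle, and make them root nodes.

Suppose that the nodes of some cell are not joined to root nodes by disjoint paths. Then this cell lies in a connected set $D$ of cells that is cut off from the root nodes by fewer nodes than the cell has. The three independent nodes show that $D$ is small. Replace $D$ by a single cell, or move it to the glued small set if it has no boundary node. If $D$ contains side links, then the side passes through both of its boundary nodes. In that case we merge $D$ and the pieces along this stretch into one piece with a virtual link. Each step reduces the number of nodes, so eventually every cell is tied. This also gives (d). After switching along the sides and tracks, (c) holds for the groups $(\Gamma\times\{\pm1\},\Gamma\times\{1\})$.
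\end{proof}

We now prove the following strengthening of Theorem \ref{main}.

\begin{theorem}\label{full}
Let $\Gamma$ be a finite group, and let $\Omega$ be a well-quasi-order with a $\Gamma$-action. The $\Gamma$-labeled graphs with marks from $\Omega$ and a bounded number of roots form a tame set.
\end{theorem}
\begin{proof}
Choose a counterexample with $|\Gamma|$ minimal. Replace $\Omega$ by a minimal $\Gamma$-invariant lower set that gives a counterexample. Then choose a bad sequence $G_0,G_1,\dots$ with as few roots as possible. Isolated vertices without marks can be ignored, since we can pass to a subsequence in which their number does not decrease.

\begin{claim}\label{three}
There is a constant so that every rooted tangle of sufficiently large order in any $G_i$ with $i\ge1$ satisfies one of the following, with that constant as the bound.
\begin{enumerate}[(i)]
\item The conclusion of Lemma \ref{sketch} holds.
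\item The conclusion of Lemma \ref{clique} holds.
\item For some mark label $\omega$ of $G_0$, a small set of bounded order contains every mark whose label is above a member of the orbit $\Gamma\omega$.
\end{enumerate}
\end{claim}
\begin{proof}
Otherwise, take a sequence of counterexamples with unbounded order. By Lemmas \ref{clique} and \ref{sketch}, the tangles control unbounded $\Gamma$-cliques. The roots are independent. Since (iii) fails, we can extend them to an independent set $S$ that has one further vertex for each mark of $G_0$. After switching, this vertex carries a mark whose label is at least as large.

Use Lemma \ref{rooting} to join $S$ to distinct trees. Choose a further tree for each vertex of $G_0$, and one for each edge. Every label is available between every two trees. So we can attach each root and mark to the tree of its vertex, and form each edge, with the required values. Thus $G_0\le G_i$, a contradiction.
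\end{proof}

Apply Proposition \ref{tangle} to $G_1,G_2,\dots$, with $k$ large. One outcome of \ref{three} holds for almost all of the resulting tangles. Outcome (i) contradicts Theorem \ref{surface}, by Lemma \ref{assemble}.

In outcome (ii), let $H$ be the proper subgroup, and fix a vertex $v_0$ of $F$. Every $A_v$ is tied to $Z\cup\{v_0\}$. Take the corresponding set $Y$. The graphs $A_v\cap Y$, rooted at $v$, $Z$, and $\partial Y-V(F)$, are tame. Their closure under switching at $v$ is a well-quasi-order with an $H$-action. So we can encode $Y$ as the $H$-labeled graph with vertex set $V(F)$ and edge set $E(F)\cap Y$, with a mark $A_v\cap Y$ at each vertex $v$. These encodings are tame, by the minimality of $|\Gamma|$. A comparison of encodings gives a comparison of the graphs $Y$, a contradiction.

In outcome (iii), let $A$ be the small set, and take $Z=\partial A$. Then $Y\cap A$ is tame. The marks of $Y-A$ have labels in a proper invariant lower set of $\Omega$, so $Y-A$ is tame too. Hence $Y$ is tame, a contradiction.
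\end{proof}

\section{Biased Graphs and Matroids}

\begin{proof}[Proof of Theorem \ref{biased}]
We may assume that $\Gamma$ is nontrivial. Let $\Lambda=\Gamma\times\Gamma\times\bZ_2$, and let
$$S=\{(1,g,0)\colon g\in\Gamma\}\cup\{(g,1,1)\colon g\in\Gamma\}.$$
This set is closed under conjugation and inversion. We claim that every excluded minor $(G,\cB)$ has a $\Lambda$-labeling in which $\cB$ is the set of cycles with value in $S$.

This is clear if every edge is a loop. Otherwise, choose a non-loop edge $e$. Let $\phi$ and $\psi$ be $\Gamma$-labelings that realize the deletion and the contraction of $e$, and extend both by the identity on $e$. Label $G$ by $\phi$, $\psi$, and the indicator of $e$. Then $\phi$ decides whether a cycle avoiding $e$ is balanced, and $\psi$ decides this for a cycle through $e$. This proves the claim.

A minor of a $\Lambda$-labeled graph gives the corresponding minor of the associated biased graph. Since the excluded minors form an antichain, Theorem \ref{main} for $\Lambda$ shows that there are finitely many of them.
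\end{proof}

\begin{proof}[Proof of Theorem \ref{matroids}]
Lift and frame matroids are unchanged by switching, and their construction commutes with deletion and with contraction of non-loop edges \cite{Z}. The rank of $X$ in a $K$-lift depends only on $r_{M(G)}(X)$ and on the subgroup generated by the values of the cycles in $X$. Switching preserves this subgroup. If $e$ is an identity-labeled non-loop edge, then the subgroup for $X$ in $G/e$ equals the subgroup for $X\cup\{e\}$ in $G$. So each of the three constructions takes minors to minors, and Theorem \ref{main} applies.
\end{proof}

Theorem \ref{matroids} bounds only those excluded minors that lie within the class of lift or frame matroids over $\Gamma$. Whether these two classes have finitely many excluded minors among all matroids is not settled here.

\end{document}
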